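# Generic isotropy and the ideal intersection property for étale groupoids

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal G$ be an étale groupoid covered by countably many open bisections. We prove that its essential C\*-algebra has the ideal intersection property if and only if a comeagre set of units has C\*-simple isotropy. The groupoid need not be minimal or Hausdorff, and its unit space need not be compact or metrizable. A local form of the criterion holds for all étale groupoids and shows that simplicity passes to every twist. We also construct a minimal second countable Hausdorff étale groupoid with a C\*-simple isotropy group whose reduced C\*-algebra is not simple. This answers a question of Boldrini and shows that the continuity hypothesis in the Crytser–Nagy simplicity theorem cannot be dropped.

## 1. Introduction

Throughout, $\mathcal G$ is an étale groupoid whose unit space $X$ is non-empty, locally compact and Hausdorff. We write $H_x=\mathcal G_x^x$ for the isotropy groups and $\mathcal I$ for the interior of the isotropy. A *twist* is a Fell line bundle $\mathcal L$ over $\mathcal G$. The essential algebra $C^*_{\rm ess}(\mathcal G,\mathcal L)$ of [KM] equals the reduced algebra when $\mathcal G$ is Hausdorff. It has the *intersection property* if every non-zero closed ideal has non-zero intersection with $C_0(X)$.

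A statement holds for *generic* $x$ if it holds off a meagre set. The trivial group counts as C\*-simple.

### Previous results

Crytser and Nagy [CrN] proved the following for minimal second countable Hausdorff $\mathcal G$. If $\mathcal I\cap H_x$ is C\*-simple at some unit $x$ *of continuous reduction*, then $C^*_r(\mathcal G)$ is simple. Continuous reduction means that the fibre at $x$ of the $C_0(X)$-algebra $C^*_r(\mathcal I)$ is canonically $C^*_r(\mathcal I\cap H_x)$. They left the converse open. For minimal group actions on compact spaces, Ozawa [Oz, Theorem 14] had shown that any one C\*-simple stabilizer suffices.

The strongest later results that I know are these.

* Kennedy, Kim, Li, Raum and Ursu [KKLRU], extending [Kaw, Bor], characterized the intersection property by the absence of essentially confined amenable sections of isotropy groups. They assume that $\mathcal G$ is Hausdorff, or σ-compact, or minimal with compact unit space. Their condition concerns the action of the whole groupoid on its space of subgroups.
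* Christensen and Neshveyev [ChN] generalized the sufficient condition of [CrN], using isotropy fibres of ideals.
* Bray and Kennedy [BrK], and independently Boldrini, treated minimal actions of countable groups on compact spaces. The reduced crossed product is simple if and only if the generic stabilizer is C\*-simple. This fails for uncountable groups [BrK].
* Boldrini [Bol] proved the same equivalence for **minimal, second countable, Hausdorff** groupoids with **compact** unit space. He leaves open whether one C\*-simple isotropy group suffices.
* With twists, the intersection property is known for topologically free groupoids [KM] and for C\*-simple groups [ByK].

### New results

A *section* is a continuous map $p$ from an open subset of $X$ to $\mathcal G$ with $p(x)\in H_x$. Its image is an open bisection contained in $\mathcal I$. A subgroupoid is *small* if it is open, contains $X$, and is covered by countably many open bisections. Thus $\mathcal G$ itself is small if it is second countable, is σ-compact, or comes from an action of a countable group.

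**Theorem A.** *For every étale groupoid $\mathcal G$, the following are equivalent.*

1. *$C^*_{\rm ess}(\mathcal G)$ has the intersection property.*
2. *$C^*_{\rm ess}(\mathcal G,\mathcal L)$ has the intersection property for every twist $\mathcal L$.*
3. *Every small subgroupoid is contained in a small subgroupoid $\mathcal H$ such that $\mathcal H_x^x$ is C\*-simple for generic $x$.*
4. *Let $\varepsilon>0$, and let $p_1,\dots,p_k$ be sections on a non-empty open set $W$ with values in $\mathcal G\setminus X$. Then there are sections $g_1,\dots,g_n$ on a non-empty open set $W'\subset W$ such that, for generic $x\in W'$ and all $j$,*
$$\Big\|\frac1n\sum_{i=1}^n g_i(x)p_j(x)g_i(x)^{-1}\Big\|_{C^*_r(H_x)}\le\varepsilon .$$

*In particular, if $\mathcal G$ is small, then $C^*_{\rm ess}(\mathcal G)$ has the intersection property if and only if $H_x$ is C\*-simple for generic $x$.*

Condition (4) involves only $\mathcal I$. So $C^*_{\rm ess}(\mathcal G)$ has the intersection property if and only if $C^*_{\rm ess}(\mathcal I)$ does.

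**Corollary B.**

1. *$C^*_{\rm ess}(\mathcal G)$ is simple if and only if $\mathcal G$ is minimal and satisfies (3), or equivalently (4). In that case $C^*_{\rm ess}(\mathcal G,\mathcal L)$ is simple for every twist.*
2. *If $\mathcal G$ is small and minimal, then $\{x:H_x\text{ is C*-simple}\}$ is comeagre when $C^*_{\rm ess}(\mathcal G)$ is simple, and meagre otherwise.*
3. *If $\mathcal G$ is second countable and Hausdorff and $C^*_r(\mathcal G)$ is simple, then a generic unit satisfies the hypothesis of the Crytser–Nagy theorem.*

These statements contain the generic-isotropy characterizations of [BrK] and [Bol], and they remove all four hypotheses of the latter. For a fixed twist over a small groupoid, Theorem 3.5 gives a necessary and sufficient condition as well.

The next theorem shows that the criterion cannot be replaced by a pointwise one. Here $\mathbb Z_2$ denotes the 2-adic integers.

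**Theorem C.** *Let $\varnothing\ne Z\subset\mathbb Z_2$ satisfy $Z+1=Z$. There are minimal Hausdorff étale groupoids $\mathcal G_Z$ and $\mathcal G'_Z$, with unit space $\mathbb Z_2$ and open isotropy, and second countable when $Z$ is countable, such that:*

* (a) *the isotropy of $\mathcal G_Z$ is C\*-simple exactly on $Z$, and $C^*_r(\mathcal G_Z)$ is not simple;*
* (b) *the isotropy of $\mathcal G'_Z$ is C\*-simple exactly off $Z$, and $C^*_r(\mathcal G'_Z)$ is simple.*

*Moreover:*

* (c) *$\mathbb F_2\wr\mathbb Z$ has a minimal action on a compact space with simple reduced crossed product, in which some open stabilizer has non-trivial centre.*

With $Z=\mathbb Z$, part (a) answers Boldrini's question negatively. It also shows that "continuous reduction" cannot be deleted from the theorem of [CrN].

With $Z=\mathbb Z_2$, we get a non-simple algebra although *every* isotropy group is C\*-simple, and a simple algebra although *no* interior isotropy group is. So the passage to small subgroupoids in (3) is needed.

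The *open stabilizer* of a point consists of the elements fixing a neighbourhood of it pointwise. Part (c) answers negatively the form of Ozawa's question that asks for every open stabilizer to be C\*-simple. That form is listed as open in [Cl, after Problem 6.2.1].

### Method and credit

We attach to each countable group $H$ a canonical proper ideal $\mathfrak J(H)\subset C^*_r(H)$, which vanishes exactly when $H$ is C\*-simple. We show that it depends on $H$ in a Borel way, and then assemble the ideals $\mathfrak J(H_x)$ into an ideal of the groupoid algebra. We do not use [KKLRU].

The localization in Section 3 adapts ideas of [CrN] and [ChN]. The blocking sets of Section 4 come from Kennedy's confined subgroups [Ken]. Their relation to the Furstenberg boundary goes back to [LM] and is also central in [BrK, Bol]. Theorem C(a) combines the Magnus expansion with the idea behind the group bundles of [HLS].

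## 2. Preliminaries

**Category.** We use the following facts, valid in any topological space; see [Ox].

* The sets with the Baire property form a σ-algebra containing the Borel sets. Functions measurable for it are called *Baire measurable*.
* A non-meagre set with the Baire property is comeagre in some non-empty open set.
* A real semicontinuous function is continuous off a meagre set.
* A set that is meagre in each member of a family of open sets is meagre in their union (the Banach category theorem).

Comeagre subsets of $X$ are dense. If $\mathcal G$ is small, the saturation of a meagre set is meagre, so every comeagre set contains an invariant comeagre set.

**Groupoid algebras.** Let $\mathcal C(\mathcal G,\mathcal L)$ be the convolution algebra spanned by the spaces $C_c(U,\mathcal L)$, where $U$ is an open bisection and elements are extended by zero. It has regular representations $\lambda_x$ on $\ell^2(s^{-1}(x),\mathcal L)$. Its completion in the norm $\sup_x\|\lambda_x(\cdot)\|$ is $C^*_r(\mathcal G,\mathcal L)$. Put $E(a)(x)=\langle\lambda_x(a)\delta_x,\delta_x\rangle$. Then $C^*_{\rm ess}(\mathcal G,\mathcal L)$ is the quotient by the ideal
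$$J_{\rm sing}=\{a: E(a^*a)(x)=0\text{ for generic }x\};$$
see [KM]. It contains $C_0(X)$ as a non-degenerate subalgebra.

**Groups.** We use three known theorems about a discrete group $H$.

* **(G1)** [KK, BKKO] The Furstenberg boundary $\partial H$ is a compact $H$-space in which the orbit closure of every probability measure contains all point masses. All stabilizers $\operatorname{Stab}(y)$ are amenable, and all fixed sets $\operatorname{Fix}(h)$ are clopen. The group is C\*-simple if and only if it acts freely on $\partial H$.
* **(G2)** [Ha, Ken] $H$ is C\*-simple if and only if, for all $p_1,\dots,p_k\ne e$ and $\varepsilon>0$, there are $g_1,\dots,g_n$ with $\|\frac1n\sum_i g_ip_jg_i^{-1}\|_{C^*_r(H)}\le\varepsilon$ for all $j$.
* **(G3)** [ByK] If $H$ is C\*-simple, then $C^*_r(H,\sigma)$ is simple for every $\mathbb T$-valued 2-cocycle $\sigma$.

## 3. Ideals and fields of ideals

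In this section $\mathcal G$ is small and $\mathcal L$ is a twist. Put
$$\mathcal C=\mathcal C(\mathcal G,\mathcal L),\qquad A=C^*_{\rm ess}(\mathcal G,\mathcal L),\qquad A_x=C^*_r(H_x,\mathcal L|_{H_x}).$$
Let $\tau_x$ be the canonical faithful trace on $A_x$. Compressing $\lambda_x$ to $\ell^2(H_x,\mathcal L)$ gives a completely positive contraction
$$\vartheta_x:C^*_r(\mathcal G,\mathcal L)\to A_x.$$
On $\mathcal C$ it is restriction to $H_x$, and $\tau_x(\vartheta_x(a))=E(a)(x)$.

For $g\in\mathcal G$, conjugation by a unit vector of $\mathcal L_g$ gives an isomorphism $\alpha_g:A_{s(g)}\to A_{r(g)}$, independent of the vector.

### Markings

A *marking* of $\mathcal G$ is a sequence $(h_n)$ of densely defined sections such that $H_x=\{h_n(x):n\in\mathbb N\}$ for generic $x$. Adding countably many densely defined sections to a marking gives a marking.

**Lemma 3.1.** *Markings exist, and $H_x\cap\overline X=\{x\}$ for generic $x$.*

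*Proof.* Let $(V_n)$ be a cover by open bisections. The isotropy $\operatorname{Iso}(\mathcal G)$ is closed and $X$ is open, so
$$R=(\operatorname{Iso}(\mathcal G)\setminus\mathcal I)\cup(\overline X\setminus X)$$
is nowhere dense. Hence $s(R)=\bigcup_n s(R\cap V_n)$ is meagre. Let $h_n$ be the section with image $V_n\cap\mathcal I$, extended by $h_n(x)=x$ outside the closure of its domain. Both assertions hold at every $x\notin s(R)$ that lies in all the domains. ∎

Fix a marking. Replace the domain of $h_n$ by the union of a maximal disjoint family of open subsets over which $h_n^*\mathcal L$ is trivial. This union is dense, and on it we can choose continuous unit vectors $u_n(x)\in\mathcal L_{h_n(x)}$.

Fix an invariant comeagre set $X_0$ on which all $u_n$ are defined, $H_x=\{h_n(x)\}_n$, and $H_x\cap\overline X=\{x\}$. Let $F$ be the free group on $w_1,w_2,\dots$. For $x\in X_0$, let $N_x$ be the kernel of the surjection $F\to H_x$, $w_n\mapsto h_n(x)$. Define a \*-homomorphism with dense range by
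$$\rho_x:\mathbb C[F]\to A_x,\qquad w_n\mapsto u_n(x).$$

Each word $w\in F$ defines a section on a neighbourhood of $X_0$. Its value at $x\in X_0$ lies in one of the open sets $X$ and $\mathcal G\setminus\overline X$. Thus

$$\text{the condition } w\in N_x\text{ is locally constant on }X_0. \tag{3.1}$$

It follows that $x\mapsto\tau_x(\rho_x(c))$ is continuous on $X_0$ for every $c\in\mathbb C[F]$. Since $\|b\|=\sup_k\tau_x((b^*b)^k)^{1/2k}$ for $b\in A_x$,

$$x\mapsto\|\rho_x(c)\|\text{ is lower semicontinuous on }X_0. \tag{3.2}$$

### Localization

**Lemma 3.2.** *Let $a\in\mathcal C$ and $x\in X_0$. There is $c\in\mathbb C[F]$ with $\rho_x(c)=\vartheta_x(a)$ and $\|\vartheta_y(a)-\rho_y(c)\|\to0$ as $y\to x$ in $X_0$. Moreover, $faf\in\mathcal C(\mathcal I,\mathcal L)$ for all $f\in C_c(X)$ supported close enough to $x$.*

*Proof.* By linearity, assume that $a\in C_c(U,\mathcal L)$, with compact support $K$ in an open bisection $U$.

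Suppose $K\cap H_x=\varnothing$. The compact set $(r,s)(K)\subset X\times X$ then misses $W\times W$ for some neighbourhood $W$ of $x$. So $\vartheta_y(a)=0$ for $y\in W$, and $faf=0$ for $f\in C_c(W)$. Take $c=0$.

Otherwise $h_n(x)\in K$ for some $n$. Put $W=h_n^{-1}(U)$, so that $U\cap s^{-1}(W)=h_n(W)$. For $y\in W$ we have $\vartheta_y(a)=\beta(y)u_n(y)$ with $\beta$ continuous. For $f\in C_c(W)$ we have $faf\in C_c(h_n(W),\mathcal L)$. Take $c=\beta(x)w_n$. ∎

By the lemma and uniform approximation, $E(a)|_{X_0}$ is continuous for every $a\in C^*_r(\mathcal G,\mathcal L)$. If $a\in J_{\rm sing}$ and $x\in X_0$, it follows that
$$\tau_x\big(\vartheta_x(a)^*\vartheta_x(a)\big)\le E(a^*a)(x)=0.$$
So $\vartheta_x$ descends to $A$ for $x\in X_0$.

Let $D\subset A$ be the closure of $\mathcal C(\mathcal I,\mathcal L)$. The subspace $\ell^2(H_x,\mathcal L)$ reduces $\lambda_x(\mathcal C(\mathcal I,\mathcal L))$. Hence, for $x\in X_0$, $D$ lies in the multiplicative domain of $\vartheta_x$, and $\vartheta_x(D)=A_x$. The \*-homomorphism $\bigoplus_{x\in X_0}\vartheta_x|_D$ is injective by the definition of $J_{\rm sing}$. Therefore

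$$\|d\|=\sup_{x\in X_0}\|\vartheta_x(d)\|\qquad(d\in D). \tag{3.3}$$

A *cutoff at $x$* is a function $f\in C_c(X)$ with $0\le f\le1$ and $f=1$ near $x$. We write $f\to x$ when the supports of the cutoffs shrink to $x$.

**Lemma 3.3.** *There is an invariant comeagre set $X_1\subset X_0$ such that*
$$\|\vartheta_x(a)\|=\lim_{f\to x}\|faf\|\qquad(x\in X_1,\ a\in A).$$

*Proof.* By (3.2), we can choose an invariant comeagre $X_1\subset X_0$ at whose points the countably many functions $y\mapsto\|\rho_y(c)\|$, $c\in\mathbb Q(i)[F]$, are continuous. Approximation in $\ell^1(F)$ gives the same for all $c\in\mathbb C[F]$.

It suffices to treat $a\in\mathcal C$. Since $\vartheta_x(faf)=\vartheta_x(a)$, we have $\|faf\|\ge\|\vartheta_x(a)\|$. Take $c$ from Lemma 3.2. For $f$ with small support, (3.3) gives
$$\|faf\|=\sup_{y\in X_0}f(y)^2\|\vartheta_y(a)\|.$$
As $f\to x$, the upper limit of the right side is at most $\|\rho_x(c)\|=\|\vartheta_x(a)\|$. ∎

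We also need a formula for moving between fibres. Let $U,V$ be open bisections, $b\in C_c(U,\mathcal L)$, $b'\in C_c(V,\mathcal L)$ and $x\in X_0$. Suppose there are $g\in U$ with $r(g)=x$ and $k\in V$ with $s(k)=x$. For $a\in\mathcal C$ and $h\in H_x$,
$$(bab')(h)=b(g)\,a(g^{-1}hk^{-1})\,b'(k).$$
If $s(g)=r(k)=y$, this gives, by continuity,

$$\vartheta_x(bab')=\alpha_g(\vartheta_y(a))\cdot b(g)b'(k)\qquad(a\in A), \tag{3.4}$$

where $b(g)b'(k)\in\mathcal L_{gk}\subset A_x$. If $s(g)\ne r(k)$, or if $g$ or $k$ does not exist, then $\vartheta_x(bdb')=0$ for all $d\in D$.

### Fields

A *field of ideals* is a family $(I_x)_{x\in Y}$, indexed by an invariant comeagre set $Y$, such that:

* each $I_x$ is a **proper** closed ideal of $A_x$;
* $\alpha_g(I_{s(g)})=I_{r(g)}$ whenever $s(g)\in Y$;
* $x\mapsto\|\vartheta_x(a)+I_x\|$ is Baire measurable for each $a\in\mathcal C$.

We may always shrink $Y$ so that $Y\subset X_1$.

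**Proposition 3.4.** *Let $(I_x)$ be a field of ideals.*

* (a) *If $I_x\ne0$ on a non-meagre set, there is $0\ne d\in D$ with $\vartheta_x(d)\in I_x$ for generic $x$.*
* (b) *If $d\in D$ and $\vartheta_x(d)\in I_x$ for generic $x$, then the closed ideal of $A$ generated by $d$ has zero intersection with $C_0(X)$.*

*Proof.* (a) If $I_x\neq0$, approximating an element of $I_x$ of norm $2$ gives $c\in\mathbb Q(i)[F]$ with
$$\|\rho_x(c)+I_x\|<1<\|\rho_x(c)\|.$$
So for one fixed $c$, the set $S$ of points satisfying these inequalities is non-meagre.

The finitely many $u_n$ occurring in $c$ have a common dense open domain $\Omega$. By the Banach category theorem, $S\cap W_0$ is non-meagre for some open $W_0$ with compact closure in $\Omega$. Multiplying by a function in $C_c(\Omega)$ equal to $1$ on $W_0$, we obtain $a\in\mathcal C(\mathcal I,\mathcal L)$ with $\vartheta_x(a)=\rho_x(c)$ on $W_0\cap X_0$. Thus $S\cap W_0$ has the Baire property, and it is comeagre in a non-empty open set $W\subset W_0$.

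Choose $0\neq f\in C_c(W)$ and put $d=f\,(|a|-1)_+\in D$. For $x\in X_0$,
$$\vartheta_x(d)=f(x)\,(|\rho_x(c)|-1)_+.$$
This is zero off $W$ and lies in $I_x$ for $x\in S$. It is non-zero when $x\in S$ and $f(x)\ne0$.

(b) Take an invariant comeagre set $Y'\subset Y$ on which $\vartheta_x(d)\in I_x$. By (3.4) and the sentence following it, $\vartheta_x(bdb')\in I_x$ for all $x\in Y'$ and $b,b'\in\mathcal C$. So $\vartheta_x$ maps the ideal generated by $d$ into $I_x$. If $f\in C_0(X)$ belongs to that ideal, then $f(x)1\in I_x$. As $I_x$ is proper, $f$ vanishes on the dense set $Y'$. ∎

**Theorem 3.5.** *For a twist $\mathcal L$ over a small groupoid, $C^*_{\rm ess}(\mathcal G,\mathcal L)$ has the intersection property if and only if every field of ideals is zero at generic points.*

*Proof.* Necessity is Proposition 3.4. For sufficiency, let $J\ne0$ be a closed ideal with $J\cap C_0(X)=0$. For $x\in X_1$ put $J_x=\overline{\vartheta_x(J)}$. This is an ideal of $A_x$, because $D$ lies in the multiplicative domain of $\vartheta_x$ and maps onto $A_x$. Formula (3.4) with $b'=b^*$ shows that the family is invariant.

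We claim that

$$\|\vartheta_x(a)+J_x\|=\inf\{\|faf+J\|: f\text{ a cutoff at }x\}. \tag{3.5}$$

The inequality $\le$ holds because $\vartheta_x$ is contractive and $\vartheta_x(faf)=\vartheta_x(a)$. For the reverse, let $j\in J$. Lemma 3.3 gives
$$\|\vartheta_x(a+j)\|=\lim_{f\to x}\|faf+fjf\|\ge\inf_f\|faf+J\|.$$

A cutoff at $x$ is also a cutoff at nearby points. So (3.5) is upper semicontinuous in $x\in X_1$, and hence Baire measurable.

Apply (3.5) to $a\in C_c(X)$ with $a(x)=1$. Since $C_0(X)$ embeds isometrically in $A/J$, we get $\|1+J_x\|\ge1$. Thus $J_x$ is proper, and $(J_x)$ is a field of ideals.

Finally, if $0\ne a\in J$, then $\tau_x(\vartheta_x(a^*a))\ne0$ on a non-meagre set, and $J_x\ne0$ there. ∎

## 4. A canonical ideal that depends measurably on the group

Let $H$ be a countable group. Call a finite set $P\subset H$ *blocking* if $\bigcup_{p\in P}\operatorname{Fix}(p)=\partial H$.

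**Lemma 4.1.** *$P$ is blocking if and only if, for all $g_1,\dots,g_m\in H$, there are $p_1,\dots,p_m\in P$ such that $\langle g_ip_ig_i^{-1}:i\le m\rangle$ is amenable. In particular, if $P\subset H\le H'$ and $P$ is blocking in $H'$, then it is blocking in $H$.*

*Proof.* If $P$ is blocking, fix $y\in\partial H$ and choose $p_i\in P$ fixing $g_i^{-1}y$. Then each $g_ip_ig_i^{-1}$ lies in the amenable group $\operatorname{Stab}(y)$.

Conversely, the condition and compactness of $P^H$ give a family $(p_g)_{g\in H}$ such that any finitely many of the elements $gp_gg^{-1}$ generate an amenable group. The group generated by all of them is amenable, so it fixes a probability measure $\mu$ on $\partial H$. Thus $p_g$ fixes $g^{-1}\mu$. Given $y\in\partial H$, choose a net with $g_i^{-1}\mu\to\delta_y$. Along a subnet $p_{g_i}$ is a constant $p\in P$, and $p$ fixes $y$. ∎

Let $\mathcal Z(H)$ be the set of amenable subgroups that meet every blocking set. It is conjugation invariant and contains each $\operatorname{Stab}(y)$. For amenable $K$, the quasi-regular representation $\lambda_{H/K}$ factors through $C^*_r(H)$. Define
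$$\mathfrak J(H)=\bigcap_{K\in\mathcal Z(H)}\ker\lambda_{H/K}\ \subset C^*_r(H).$$
This is a proper ideal, and it is preserved by group isomorphisms.

**Lemma 4.2.**

* (a) *$\mathfrak J(H)=0$ if and only if $H$ is C\*-simple.*
* (b) *If $H\le H'$ and every blocking subset of $H$ is blocking in $H'$, then $\mathfrak J(H)\subset\mathfrak J(H')$.*

*Proof.* (a) One direction is clear. Suppose $H$ is not C\*-simple. Let $\pi$ be the permutation representation on $\ell^2(\partial H)$. It factors through $C^*_r(H)$ because the stabilizers are amenable.

Let $K\in\mathcal Z(H)$. By compactness, the open sets $\operatorname{Fix}(p)$ with $p\notin K$ do not cover $\partial H$. So $\operatorname{Stab}(y)\subset K$ for some $y$. Since $K$ is amenable, induction in stages shows that $\lambda_{H/K}$ is weakly contained in $\lambda_{H/\operatorname{Stab}(y)}$. Hence $\ker\pi\subset\mathfrak J(H)$.

It remains to show that $\ker\pi\ne0$, which we do as in [BKKO]. If $\pi$ is faithful, the canonical trace extends to a state $\psi$ on $B(\ell^2(\partial H))$. By (G1), there is $h\ne e$ such that $q=1_{\operatorname{Fix}(h)}$ is a non-zero element of $C(\partial H)$, acting by multiplication. By (G1) again, after composing $\psi$ with some $\operatorname{Ad}\pi(g)$ we may assume $\psi(q)>1/2$. The new state still extends the trace. Now $\pi(h)=q+(1-q)\pi(h)(1-q)$, so
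$$0=|\psi(\pi(h))|\ge\psi(q)-\psi(1-q)>0,$$
a contradiction.

(b) For $K\in\mathcal Z(H')$, the restriction of $\lambda_{H'/K}$ to $H$ is a direct sum of representations $\lambda_{H/(H\cap gKg^{-1})}$. By hypothesis, each $H\cap gKg^{-1}$ belongs to $\mathcal Z(H)$. ∎

Let $\mathcal N\subset\{0,1\}^F$ be the space of normal subgroups of $F$.

**Lemma 4.3.** *For finite $P\subset F$, the set of $N\in\mathcal N$ such that the image of $P$ is blocking in $F/N$ is Borel. For $c\in\mathbb C[F]$, the function $N\mapsto\|c+\mathfrak J(F/N)\|$ is Borel.*

*Proof.* For finite $S,T\subset F$, let $\mathcal A(S,T)$ be the set of $N$ such that the image of $\langle S\rangle$ in $F/N$ is amenable and disjoint from the image of $T$. Disjointness is a closed condition. Amenability is Borel by the Følner criterion: there are countably many finite subsets of $\langle S\rangle$, and each Følner inequality for the image of such a subset is a clopen condition on $N$. So $\mathcal A(S,T)$ is Borel. Lemma 4.1 now gives the first assertion.

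Let $\mathcal B(S,T)$ be the set of $N$ for which some $K\in\mathcal Z(F/N)$ contains the image of $S$ and misses the image of $T$. Then $N\in\mathcal B(S,T)$ if and only if the following holds:

> For every finite list $P_1,\dots,P_m$ of finite subsets of $F$ with blocking images in $F/N$, there are $p_i\in P_i$ with $N\in\mathcal A(S\cup\{p_1,\dots,p_m\},T)$.

Necessity is immediate. For sufficiency, enumerate all finite sets with blocking image and apply König's lemma. This produces an increasing union of amenable groups with the required properties. All quantifiers in the displayed condition range over countable sets, so $\mathcal B(S,T)$ is Borel.

Finally, let $t\ge0$. We have $\|c+\mathfrak J(F/N)\|>t$ if and only if there are $b\in\mathbb Q(i)[F]$ and $K\in\mathcal Z(F/N)$ with
$$\big\langle\lambda_{(F/N)/K}\big(b^*(c^*c-t^2)b\big)\delta_K,\delta_K\big\rangle>0.$$
The left side is the sum of the coefficients of $b^*(c^*c-t^2)b$ over the words whose images lie in $K$. For fixed $b$, the existence of $K$ therefore defines a finite union of sets $\mathcal B(S,T)$. ∎

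**Corollary 4.4.** *If $\mathcal G$ is small and the twist is trivial, then $(\mathfrak J(H_x))_x$ is a field of ideals. The set $\{x:H_x\text{ is C*-simple}\}$ has the Baire property.*

*Proof.* Properness and invariance are clear. By (3.1), $x\mapsto N_x$ is continuous on $X_0$. So $x\mapsto\|\rho_x(c)+\mathfrak J(H_x)\|$ is Borel on $X_0$. For $a\in\mathcal C$,
$$\|\vartheta_x(a)+\mathfrak J(H_x)\|=\inf_{c\in\mathbb Q(i)[F]}\Big(\|\rho_x(c)+\mathfrak J(H_x)\|+\|\vartheta_x(a)-\rho_x(c)\|\Big).$$
The last term is lower semicontinuous on $X_0$, by Lemma 3.2 and (3.2). This proves measurability.

By Lemma 4.2(a), $H_x$ is C\*-simple if and only if $\|\rho_x(c)+\mathfrak J(H_x)\|=\|\rho_x(c)\|$ for all $c\in\mathbb Q(i)[F]$. This is a Borel condition on $X_0$. ∎

## 5. Proofs of Theorem A and Corollary B

### Small groupoids

Let $\mathcal G$ be small. If $C^*_{\rm ess}(\mathcal G)$ has the intersection property, then $\mathfrak J(H_x)=0$ generically, by Theorem 3.5 and Corollary 4.4. So $H_x$ is generically C\*-simple.

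Conversely, suppose $H_x$ is generically C\*-simple, and let $\mathcal L$ be a twist. By (G3), $A_x$ is generically simple. Every field of ideals is then generically zero, and Theorem 3.5 gives the intersection property.

### Arbitrary groupoids

Now let $\mathcal G$ be arbitrary. Countably many open bisections, together with $X$, generate a small subgroupoid.

If $\mathcal H$ is small, the restriction of $\lambda_x$ to $\mathcal C(\mathcal H,\mathcal L)$ splits along the $\mathcal H$-orbits in $s^{-1}(x)$ into regular representations of $\mathcal H$, including the one at $x$. Hence $C^*_r(\mathcal H,\mathcal L)\subset C^*_r(\mathcal G,\mathcal L)$. This inclusion preserves $E$, so
$$C^*_{\rm ess}(\mathcal H,\mathcal L)\subset C^*_{\rm ess}(\mathcal G,\mathcal L).$$
Every element of the larger algebra is a limit of a sequence in $\mathcal C(\mathcal G,\mathcal L)$, and so lies in one of these subalgebras.

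**(3)⇒(2).** A non-zero ideal has non-zero intersection with $C^*_{\rm ess}(\mathcal H,\mathcal L)$ for some $\mathcal H$ as in (3). By the small case, it has non-zero intersection with $C_0(X)$.

**(2)⇒(1)** is trivial.

**(1)⇒(3).** Let $P$ be a finite set of densely defined sections. For a small $\mathcal H$ containing their images, put
$$B(P,\mathcal H)=\{x: P(x)\text{ is defined and is blocking in }\mathcal H_x^x\}.$$
Adding $P$ to a marking of $\mathcal H$, we see from (3.1) and Lemma 4.3 that this set has the Baire property. By Lemma 4.1, it decreases as $\mathcal H$ increases.

*Claim. There is a small $\mathcal H_P$ containing the images of $P$ such that $B(P,\mathcal H_P)\setminus B(P,\mathcal K)$ is meagre for every small $\mathcal K\supset\mathcal H_P$.*

Call a non-empty open set $W$ *removable* if $W\cap B(P,\mathcal K)$ is meagre for some small $\mathcal K$ containing the images of $P$. Take a maximal disjoint family $(W_i)$ of removable sets. Let $\mathcal K_i$ be a witness for $W_i$, with marking $(h_{i,n})_n$. For each $n$, the restrictions of the $h_{i,n}$ to the sets $W_i$ glue to a single section $k_n$. Let $\mathcal H_P$ be generated by $X$ and the images of $P$ and of the $k_n$.

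For generic $x\in W_i$ we have $(\mathcal K_i)_x^x\subset(\mathcal H_P)_x^x$. Therefore $B(P,\mathcal H_P)$ is meagre in every $W_i$.

Suppose that $B(P,\mathcal H_P)\setminus B(P,\mathcal K)$ is non-meagre. Then it is comeagre in a non-empty open set $W$. This $W$ is removable, so it meets some $W_i$. But then $B(P,\mathcal H_P)$ is both meagre and comeagre in $W\cap W_i$, which is impossible. This proves the claim.

Start from a small $\mathcal H_0$. Inductively choose increasing small subgroupoids $\mathcal H_m$ with increasing markings $M_m$, such that $\mathcal H_{m+1}\supset\mathcal H_P$ for all finite $P\subset M_m$. The union $\mathcal H$ is small and is marked by $\bigcup_mM_m$.

Let $\mathcal K\supset\mathcal H$ be small. Apply the claim to the countably many finite subsets of $\bigcup_m M_m$. It shows that, for generic $x$, every blocking subset of $\mathcal H_x^x$ is blocking in $\mathcal K_x^x$. By Lemma 4.2(b),

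$$\mathfrak J(\mathcal H_x^x)\subset\mathfrak J(\mathcal K_x^x)\quad\text{for generic }x. \tag{5.1}$$

Suppose that $\mathcal H_x^x$ is not generically C\*-simple. Write $D(\mathcal H)$ for the algebra $D$ of Section 3 formed from $\mathcal H$. Proposition 3.4(a) gives $0\ne d\in D(\mathcal H)$ with $\vartheta_x(d)\in\mathfrak J(\mathcal H_x^x)$ generically.

For each small $\mathcal K\supset\mathcal H$ we have $D(\mathcal H)\subset D(\mathcal K)$, compatibly with the maps $\vartheta_x$. By (5.1) and Proposition 3.4(b), the ideal generated by $d$ in $C^*_{\rm ess}(\mathcal K)$ has zero intersection with $C_0(X)$.

Every element of the ideal generated by $d$ in $C^*_{\rm ess}(\mathcal G)$ lies in one of these ideals, because approximating it requires only countably many bisections. This contradicts (1).

**(3)⇒(4).** Extend the $p_j$ by units on $X\setminus\overline W$. Choose $\mathcal H$ as in (3) containing their images, and a marking of $\mathcal H$ that includes them. By (G2), a generic $x\in W$ satisfies the required inequalities for some finite tuple of sections from the marking. Here we use that reduced norms do not change on passing to a larger group.

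There are countably many tuples. By (3.2), the inequalities for a fixed tuple define a relatively closed subset of $X_0$. One of these sets is non-meagre in $W$, hence comeagre in a non-empty open $W'\subset W$. Shrink $W'$ into the domains of the sections in that tuple.

**(4)⇒(3).** Suppose a small $\mathcal H_m$ with marking $M_m$ is given. For non-empty finite $P\subset M_m$, put
$$W_P=\bigcap_{p\in P}p^{-1}(\mathcal G\setminus\overline X).$$
Fix $l\ge1$. By (4) and Zorn's lemma, there is a disjoint family of open sets with dense union in $W_P$, each carrying a tuple as in (4) for $P$ and $\varepsilon=1/l$. For each $i$, glue the $i$-th members of these tuples, where they exist, to a single section.

As $P,l,i$ vary, this gives countably many sections. Adjoin them to $\mathcal H_m$ to get a small $\mathcal H_{m+1}$, and choose a marking $M_{m+1}\supset M_m$ of it.

Start from any small $\mathcal H_0$ and let $\mathcal H=\bigcup_m\mathcal H_m$. By Lemma 3.1, for generic $x$ every non-empty finite subset of $\mathcal H_x^x\setminus\{x\}$ has the form $P(x)$, with $P$ a finite subset of some $M_m$ and $x\in W_P$. For each $P$ and $l$, the Banach category theorem shows that the averaging inequalities hold at a generic point of $W_P$, with conjugating elements in $\mathcal H_x^x$. By (G2), $\mathcal H_x^x$ is generically C\*-simple. This completes the proof of Theorem A. ∎

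### Proof of Corollary B

(1) It suffices to recall why $A=C^*_{\rm ess}(\mathcal G,\mathcal L)$ is simple exactly when $\mathcal G$ is minimal and $A$ has the intersection property. Any closed ideal meets $C_0(X)$ in $C_0(U)$ for an open invariant set $U$, and it equals $A$ if $U=X$. Conversely, for open invariant $U$, the closed span of $A\,C_0(U)$ is an ideal. An approximate unit of $C_0(U)$ shows that this ideal meets $C_0(X)$ exactly in $C_0(U)$. Now apply Theorem A.

(2) The set is invariant, and it has the Baire property by Corollary 4.4. If it is non-meagre, it is comeagre in a non-empty open set. By minimality it is then comeagre near every point, hence comeagre. Apply (1).

(3) The units of continuous reduction form a dense $G_\delta$ by [CrN]. Intersect it with $X_0$, where $H_x\subset\mathcal I$, and with the comeagre set from (2). ∎

## 6. Proof of Theorem C

Let $X=\mathbb Z_2$, and let $v$ be the 2-adic valuation, with $v(0)=\infty$. The group $\mathbb Z$ acts freely and minimally on $X$ by translation.

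### (a) C\*-simple isotropy without simplicity

For $S\subset Z$, let $F(S)$ be the free group on $\{a_z:z\in S\}$. Let $R$ be the ring of formal power series over $\mathbb Z/2\mathbb Z$ in non-commuting variables $t_z$, $z\in Z$. Define the Magnus homomorphism
$$\mu:F(Z)\to R^\times,\qquad \mu(a_z)=1+t_z.$$

Fix $x\in X$. Call a monomial $t_{z_1}\cdots t_{z_n}$, $n\ge1$, *$x$-forbidden* if
$$v(z_i-x)<n-1\quad\text{for all }i.$$
Call a monomial *$x$-allowed* if none of its consecutive subwords is $x$-forbidden. Monomials of length one are allowed, and no forbidden monomial contains $t_x$.

The series containing no $x$-allowed monomial form a two-sided ideal $R_x$. Put
$$N_x=\{g\in F(Z):\mu(g)-1\in R_x\},\qquad Q_x=F(Z)/N_x.$$
Each $a_z$ has non-trivial image in $Q_x$. Let $B_x$ be the image of $F(Z\setminus\{x\})$ in $Q_x$. It is non-trivial because $Z$ is infinite.

*Step 1: $B_x$ is locally finite.* Let $S\subset Z\setminus\{x\}$ be finite and non-empty. Every monomial in the variables $t_z$, $z\in S$, of length greater than $1+\max_{z\in S}v(z-x)$ is forbidden. So the image of $F(S)$ lies in a finite subring of $R/R_x$.

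*Step 2: if $x\in Z$, then $Q_x=B_x*\langle a_x\rangle\cong B_x*\mathbb Z$.* Consider $g=g_1\cdots g_k$, with factors taken alternately from $F(Z\setminus\{x\})\setminus N_x$ and from $\langle a_x\rangle\setminus\{e\}$. Each $\mu(g_i)-1$ contains a non-constant allowed monomial $m_i$. For powers of $a_x$, this holds because $(1+t_x)^n\ne1$ when $n\neq0$.

The product $m=m_1\cdots m_k$ is allowed: a forbidden subword contains no $t_x$, so it would lie within one $m_i$. The monomial $m$ has exactly $k$ maximal blocks, alternately powers of $t_x$ and words without $t_x$. Each factor $\mu(g_i)$ can contribute to only one block. Hence $m$ arises in exactly one way in the expansion of $\mu(g_1)\cdots\mu(g_k)$, and its coefficient is $1$. Thus $g\notin N_x$.

*Step 3: for each $g\in F(Z)$, the set $\{x:g\in N_x\}$ is clopen.* Whether a given monomial is $x$-allowed is locally constant in $x$. So $g\notin N_x$ is an open condition.

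Suppose $g\in N_x\cap F(Z\setminus\{x\})$. For the finitely many letters $a_z$ of $g$, the numbers $v(z-y)$ are constant for $y$ near $x$. So $g\in N_y$ for such $y$.

By Step 2 (trivially, if $x\notin Z$), every element of $N_x$ is a finite product of conjugates of elements of $N_x\cap F(Z\setminus\{x\})$. Hence $g\in N_x$ is also an open condition.

*Step 4: the groupoid.* Let $\mathbb Z$ act on $F(Z)$ by translating indices. Then $n$ carries $N_x$ to $N_{x+n}$. Let $\Gamma=F(Z)\rtimes\mathbb Z$ act on $X$ through $\mathbb Z$. By Step 3, $\{(g,x):g\in N_x\}$ is a clopen normal subgroup bundle of $\Gamma\ltimes X$. Let $\mathcal G_Z$ be the quotient.

The images of the sets $\{\gamma\}\times X$ are compact open bisections covering $\mathcal G_Z$. Any two of them agree exactly over a clopen subset of $X$. Thus $\mathcal G_Z$ is Hausdorff and étale, and it is second countable if $Z$ is countable. It is minimal. Its isotropy is the open image of $F(Z)\times X$, with fibres $Q_x$.

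For $x\in Z$, the free product $Q_x=B_x*\mathbb Z$ is C\*-simple by [PS], since $B_x$ is non-trivial. For $x\notin Z$, the group $Q_x=B_x$ is non-trivial and amenable, so it is not C\*-simple.

*Step 5: non-simplicity.* Fix $z_0\in Z$. Let $\mathcal H$ be any small subgroupoid containing the image of $\{a_{z_0}\}\times X$. Open bisections are homeomorphic to open subsets of $X$, so $\mathcal H$ is Lindelöf. It therefore lies in the image of $(F(Z_0)\rtimes\mathbb Z)\times X$ for some countable invariant $Z_0\subset Z$.

For $x\notin Z_0$, the group $\mathcal H_x^x$ is a non-trivial subgroup of $B_x$, so it is not C\*-simple. As $Z_0$ is meagre, condition (3) fails. By Corollary B, $C^*_r(\mathcal G_Z)$ is not simple. ∎

### (b) Simplicity without C\*-simple isotropy

Write $\mathbb F_2=\langle a,b\rangle$ for the free group of rank two. Choose decreasing finite-index normal subgroups $T_k$, $k\ge0$, with trivial intersection. Put $L_k=\langle a\rangle T_k$ and $L_\infty=\langle a\rangle$.

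If $g$ lies in every $L_k$, then $[g,a]\in\bigcap_kT_k=\{e\}$, so $g\in\langle a\rangle$. Thus $L_k$ decreases to $L_\infty$. For finite $k$, the group $L_k$ is non-abelian and free.

Let $\Lambda=\bigoplus_{z\in Z}\mathbb F_2$, and put
$$K_x=\bigoplus_{z\in Z}L_{v(z-x)}\le\Lambda.$$
The map $x\mapsto K_x\in\{0,1\}^\Lambda$ is continuous, and the shift by $n$ carries $K_x$ to $K_{x+n}$. So
$$\mathcal G'_Z=\{(ng,x):n\in\mathbb Z,\ x\in X,\ g\in K_x\}$$
is an open subgroupoid of $(\Lambda\rtimes\mathbb Z)\ltimes X$. It is minimal and Hausdorff, and it is second countable if $Z$ is countable. Its isotropy is open, with fibres $K_x$.

For $x\in Z$, the group $K_x$ has the central subgroup $L_\infty$, so it is not C\*-simple. For $x\notin Z$, it is a direct sum of non-abelian free groups. It is then C\*-simple, because simplicity passes to minimal tensor products and inductive limits.

As in Step 5, every small subgroupoid lies in $\mathcal G'_{Z_0}$ for some countable invariant $Z_0\subset Z$. This subgroupoid is small, and its isotropy is C\*-simple off $Z_0$. So (3) holds, and $C^*_r(\mathcal G'_Z)$ is simple. ∎

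### (c) An action on a compact space

Take $Z=\mathbb Z$ in (b), and let $G=\Lambda\rtimes\mathbb Z=\mathbb F_2\wr\mathbb Z$. Let $\mathcal U\subset\{0,1\}^G$ be the closure of the conjugacy class of $K_0$. It contains every $K_x$. We show that $\mathcal U$ is minimal under conjugation.

Let $K\in\mathcal U$. Then $K$ is a limit of $\Lambda$-conjugates of groups $K_{m_i}$ with $m_i\in\mathbb Z$, and we may assume $m_i\to x\in X$. So $K=\bigoplus_zK(z)$ for subgroups $K(z)\le\mathbb F_2$. For $z\ne x$, the group $K(z)$ is conjugate to $L_{v(z-x)}$, because a finite-index subgroup has only finitely many conjugates.

Choose integers $n_j$ with $0\ne x_j:=x+n_j\to0$. Shift $K$ by $n_j$. Then conjugate by an element of $\Lambda$ so that the result agrees with $K_{x_j}$ in all coordinates $z\neq x_j$ with $|z|\le j$. Each fixed integer differs from $x_j$ for large $j$, so these conjugates of $K$ converge to $K_0$. Hence $\mathcal U$ is minimal.

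By [MT, Theorem 1.1], every closed invariant set of subgroups of $G$ is the image of an everywhere continuous stabilizer map on some compact $G$-space. Apply this to $\mathcal U$ and pass to a minimal closed invariant subset $Y$. Since $\mathcal U$ is minimal, $Y$ still maps onto $\mathcal U$. By continuity, every stabilizer in $Y$ equals the open stabilizer.

Some stabilizer is a C\*-simple group $K_x$ with $x\notin\mathbb Z$. So $C(Y)\rtimes_rG$ is simple by [Oz, Theorem 14]. Another open stabilizer is $K_0$, which has non-trivial centre. ∎
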